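\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\R\mathrm{P}}
\newcommand{\lag}{\mathcal{B}}

\title{Incircular nets and sets with few ordinary circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Consider $n$ oriented lines in the hyperbolic, elliptic or Euclidean plane, no three of them parallel, and suppose that at most $Kn^2$ oriented circles touch exactly three of them, where $K\ge1$. We show that, after changing $O(K)$ lines, either all lines touch one circle or they form a periodic checkerboard incircular net. This follows from a structure theorem for point sets in space with few ordinary planes. It was known for $K$ up to a small power of $n$, and we prove it for all $K$, with an error term of optimal order. The same method gives linear stability in Sylvester's orchard problem.

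\section{Introduction}

The incidence theorems of Pappus, Pascal and Miquel have a common explanation: the points involved lie on a curve of genus one, and incidence is an addition law. Finite subgroups of such curves therefore give configurations with far more incidences than a count of parameters would suggest. Whether there is any other source of so many incidences is an old question. It goes back to Sylvester's \emph{orchard problem}, which asks for $n$ points with as many three-point lines as possible.

In Laguerre geometry such configurations appear as \emph{incircular nets}. These were introduced by B\"ohm \cite{Bo}, and their checkerboard version was studied in \cite{AB,BST}. Bobenko, Lutz, Pottmann and Techter \cite{BLPT} showed that, in each of the three space forms, the lines of a checkerboard incircular net touch a \emph{hypercycle}, that is, they lie on a quartic curve in the Laguerre quadric. They also showed that the incircles are indexed by the vertices of an octahedral grid. In these results the combinatorics of the net is prescribed. Here we prescribe no combinatorics and only count circles. We prove that if the circle touching three of the lines touches a fourth one for all but a small fixed proportion of the triples, then the hypercycle and the net are forced.

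Theorems of this kind begin with Green and Tao \cite{GT}. They described the sets of $n$ points in the plane with at most $Kn$ \emph{ordinary lines} (lines through exactly two of the points), provided that $n\ge\exp\exp(CK^C)$. Their intermediate results allow $K$ to be a small power of $n$ when few points are collinear. Lin, Makhul, Nassajian Mojarrad, Schicho, Swanepoel and de Zeeuw \cite{LMN} deduced the analogue for ordinary circles, under the same doubly exponential condition. For sets in space with at most $Kn^2$ \emph{ordinary planes}, Ball \cite{Ba} proved that all but $O(K)$ points lie on the intersection of two quadrics if $K=o(n^{1/7})$. Lin and Swanepoel \cite{LS} obtained the group structure for $n\ge CK^8$. These are the widest ranges known to us. Much weaker incidence hypotheses suffice if the points are assumed in advance to lie on a curve of bounded degree \cite{ES,RSZ}.

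The goal of this paper is to remove the restriction on $K$ for ordinary planes, and hence for ordinary circles in M\"obius and Laguerre geometry. The resulting theorem has content up to $K=cn$, where a fixed proportion of all triples is exceptional. In that range Euler's formula only produces pieces of a grid of bounded size, each on its own curve. The new ingredient is an argument that passes through all scales and shows that these curves merge into a bounded number. In the plane it proves that $n$ points with no four collinear and at least $n^2/6-Kn$ three-point lines lie on a cubic, up to $O(K)$ exceptions, again for all $K\ge1$. Our planar theorem needs a bound on the number of collinear points, and we do not settle the question of Elekes and Szab\'o \cite{ES} about sets with only $\delta n^2$ collinear triples.

In Section \ref{sec:statement} we describe the extremal sets and state the structure theorem. In Section \ref{sec:grids} we find octahedral grids in the dual arrangement of planes. The use of Euler's formula and of the Cayley--Bacharach property there follows Green and Tao \cite{GT} and Ball \cite{Ba}. Section \ref{sec:growth} contains the argument across scales. It is based on the cutting lemma, which Solymosi \cite{So} used at a single scale to localize dense configurations. In Section \ref{sec:proof} we prove the structure theorem, and in Section \ref{sec:nets} we apply it to Laguerre geometry. The planar case is treated in Appendix \ref{sec:planar}.

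\section{Ordinary planes and coset configurations}
\label{sec:statement}

In this section we introduce the examples and state the main result. Throughout, constants in $O(\cdot)$ are absolute, and irreducibility of curves is meant over $\mathbb{C}$. By B\'ezout's theorem and a generic projection, two space curves of degree at most four without a common component share at most $16$ points.

\begin{definition}
Let $P\subset\RP^3$ be a finite set with no three points collinear. A plane is \emph{ordinary} if it contains exactly three points of $P$.
\end{definition}

By a \emph{base curve} we mean an intersection $Z$ of two real quadrics which is either an irreducible quartic or a union of two distinct smooth conics, and whose components have infinitely many real points. We write $Z=\Gamma_1\cup\Gamma_2$, with $\Gamma_1=\Gamma_2$ in the irreducible case. An irreducible base curve is not planar. In the reducible case the plane of each conic meets $Z$ in that conic only.

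A base curve has arithmetic genus one, and Abel's theorem takes the following classical form (cf.\ \cite{LS}). The real points of $\Gamma_i$ that are smooth on $Z$ can be identified with an abelian group $G$, the same for $i=1,2$, and there is $\omega\in G$ such that
\begin{equation}
\label{eq:abel}
a,a'\in\Gamma_1,\ b,b'\in\Gamma_2\ \text{ form a plane section of } Z
\quad\Longleftrightarrow\quad a+a'+b+b'=\omega .
\end{equation}
Points are counted with multiplicity. The group $G$ is $\R$, $\R^\times$, $\R/\Z$ or, for an irreducible curve only, $\R/\Z\times\Z/2$.

\begin{definition}
Let $H\subset G$ be a finite subgroup and let $x,y\in G$ satisfy $\omega\in 2x+2y+H$, with $x=y$ if $Z$ is irreducible. The union of $x+H\subset\Gamma_1$ and $y+H\subset\Gamma_2$ is called a \emph{coset configuration}.
\end{definition}

The vertex sets of regular prisms and antiprisms are examples on two conics.

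\begin{theorem}[Structure theorem]
\label{thm:main}
There is an absolute constant $C$ with the following property. Let $P\subset\RP^3$ be a set of $n$ points, no three collinear, with at most $Kn^2$ ordinary planes, where $K\ge1$. Then
\begin{enumerate}
\item all but at most $CK$ points of $P$ lie in one plane, or
\item $P$ differs from a coset configuration in at most $CK$ points.
\end{enumerate}
\end{theorem}

\begin{remark}
The converse holds as well. By \eqref{eq:abel}, an ordinary plane of a large coset configuration is tangent to $Z$ at one of its three points, so there are $O(n^2)$ of them. Adding or removing a point changes the number of ordinary planes by $O(n^2)$. Hence every set as in (i) or (ii) has $O(Kn^2)$ ordinary planes, and the error term has the optimal order.
\end{remark}

\section{Octahedral grids in arrangements of planes}
\label{sec:grids}

In this section $P$ is as in Theorem \ref{thm:main} and does not lie in a plane. We show that most vertices of the dual arrangement are surrounded by an octahedral grid, and that each such grid lies on a base curve.

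\subsection{Regular vertices}

Consider first an arrangement of lines in $\RP^2$, not all concurrent, and let $m(v)$ be the number of lines through a vertex $v$. We call $v$ \emph{regular} if $m(v)=3$ and the six faces at $v$ are triangles.

\begin{lemma}
\label{lem:melchior}
If $t_2$ is the number of double points, then $\sum_{v\text{ irregular}}m(v)\le14\,t_2$.
\end{lemma}

\begin{proof}
Let $t_k$ count the vertices on $k$ lines and $f_s$ the faces with $s$ sides. Euler's formula gives Melchior's identity \cite{Me}
\[
t_2=3+\sum_{k\ge4}(k-3)t_k+\sum_{s\ge4}(s-3)f_s .
\]
The sum in the lemma is at most $2t_2+\sum_{k\ge4}kt_k+3\sum_{s\ge4}sf_s\le 2t_2+12t_2$.
\end{proof}

Now let $p^*$ be the plane dual to $p\in P$, and consider the arrangement of these $n$ planes. Its vertices correspond to the planes spanned by $P$, and we write $m(v)$ for the number of planes $p^*$ through $v$. Each line of the arrangement lies in exactly two planes, and the cells are convex polytopes. On a plane $f^*$ the others cut out $n-1$ distinct lines, not all concurrent, whose double points are the ordinary planes through $f$. We call a vertex \emph{regular} if it is regular in each of its planes. In that case $m(v)=4$.

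\subsection{Octahedral grids}

The following is a finite version of the grids in \cite[Section 8.6]{BLPT}.

\begin{definition}
\label{def:grid}
An \emph{octahedral grid of size $L$} consists of four sequences $(p^r_i)_{|i|\le L}$, $r=1,\dots,4$, of points of $P$, all $8L+4$ points being distinct, with the following properties.
\begin{enumerate}
\item If $i_1+i_2+i_3+i_4=0$, then $p^1_{i_1},p^2_{i_2},p^3_{i_3},p^4_{i_4}$ lie in a plane $v(i_1,i_2,i_3,i_4)$ that contains no other point of $P$. We call it a \emph{grid plane}.
\item If two indices are fixed and the other two vary, the grid planes are consecutive vertices on a line of the arrangement.
\end{enumerate}
The vertex $v(0,0,0,0)$ is called an \emph{$L$-center}.
\end{definition}

\begin{proposition}
\label{prop:centers}
For every $L$ there is a constant $C_L$ such that, for $n\ge C_L$,
\[
\sum_{v\text{ not an $L$-center}}m(v)\le C_LKn^2 .
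\]
\end{proposition}

\begin{proof}
\emph{Counting.} Each ordinary plane is a double point in three of the planes $f^*$. A vertex with $m(v)\ne4$ is irregular in all its planes, and an irregular vertex with $m(v)=4$ is irregular in at least one. So Lemma \ref{lem:melchior} gives
\[
\sum_{v\text{ irregular}}m(v)\bigl(m(v)-1\bigr)=O(Kn^2).
\]
The summand is the number of edges at $v$, and a regular vertex has $12$ edges. Following shortest paths, we see that the vertices within $R$ edges of an irregular vertex have total multiplicity $O(12^RKn^2)$. It remains to show that $w$ is an $L$-center if all vertices within $R$ edges of $w$ are regular, where $R$ and $n$ are large in terms of $L$.

\emph{The cells near $w$.} The link of a regular vertex is cut out by four great circles in general position. It consists of eight triangles and six quadrilaterals, and each of its edges separates a triangle from a quadrilateral. Let $xyz$ be a $2$-face near $w$. At each of $x,y,z$, one of the two adjacent cells has degree $3$ and the other has degree $4$. So one of the two cells has two adjacent vertices of degree $3$. All faces at these vertices are triangles, and therefore this cell is a tetrahedron.

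The other cell then has degree $4$ at $x$, $y$ and $z$. Let $xyz'$, $yzx'$, $zxy'$ be its faces adjacent to $xyz$. The remaining faces at $x,y,z$ are $xy'z'$, $yz'x'$, $zx'y'$. Since $x'$ has degree at most $4$, the triangle $x'y'z'$ is a face too, and the cell is an octahedron. Thus near $w$ every $2$-face separates a tetrahedron from an octahedron, and every edge lies in four cells.

\emph{Development.} The same is true in the honeycomb that the planes $x_r\in\Z$ cut out of the space $\{x\in\R^4: x_1+\dots+x_4=0\}$. Let $D$ be its convex part $|x_r|\le L+1$. Map a tetrahedron at $0$ isomorphically to a tetrahedron at $w$, with $0\mapsto w$. An isomorphism between faces of two tetrahedra, or of two octahedra, extends uniquely to the cells. So the map continues along every chain of adjacent cells, and continuing once around an edge gives back the same isomorphism. Since $D$ is a ball, we obtain a cellular map from $D$ to the arrangement. Only finitely many chains are involved, so they stay among regular vertices if $R$ is large. On the link of an interior vertex the map is a covering of $2$-spheres, hence bijective.

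Opposite $2$-faces at an interior edge are mapped to opposite $2$-faces. Therefore the plane $x_r=i$, $|i|\le L$, is mapped into a single plane $(p^r_i)^*$, and (i) and (ii) hold. Two planes $x_r=i$ and $x_s=j$ with $r\ne s$ cross along an interior edge, so $p^r_i\ne p^s_j$. Finally, suppose that $p^1_i=p^1_j$ with $i\neq j$. Then $v(i,0,0,-i)=v(j,0,0,-j)$, so the line $(p^2_0)^*\cap(p^3_0)^*$ closes up after at most $2L$ regular vertices. This gives $n-2\le4L$, which is false for large $n$. The other sequences are treated in the same way.
\end{proof}

\subsection{The base curve of a grid}

We use the lemma on associated points \cite[Section 8.1]{BLPT}: if three quadrics meet in exactly eight distinct points, then a quadric through seven of them contains the eighth.

\begin{proposition}
\label{prop:curve}
An octahedral grid of size $L\ge10$ lies on a base curve $Z$. If $Z$ is reducible, each conic contains two of the four sequences, and its plane contains no point of the other two.
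\end{proposition}

\begin{proof}
For indices with $i_1+\dots+i_4=-2$, call the eight points $p^r_{i_r},p^r_{i_r+1}$ the \emph{box} $(i_1,\dots,i_4)$. Raising two of the four indices by one gives six grid planes. They form three pairs, each of which contains the box. Two planes from different pairs share two points of the box, and each plane of the third pair contains exactly one of these two. Hence the three pairs of planes meet in exactly the eight points of the box, and a quadric through seven of them contains the eighth.

There are two independent real quadrics through $p^3_1$ and seven points of the box $(0,0,-1,-1)$. They contain that box. The boxes $(-1,0,0,-1)$, $(0,-1,0,-1)$, $(-1,-1,0,0)$ then show that they contain all points with $|i|\le1$. If they contain all points with $|i|\le t<L$, then the boxes $(t,-t,-1,-1)$ and $(-t-1,t-1,0,0)$, with their permutations, give all points with $|i|\le t+1$. So both quadrics contain the grid.

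The quadruples $v(i,-i,i,-i)$ are pairwise disjoint, lie in distinct planes, and number at least $21$. We call them \emph{diagonal}. If the two quadrics had a common plane, the grid would lie in this plane and a line. The line contains at most two points of $P$, so two diagonal quadruples would span the same plane, which is impossible. Thus the quadrics meet in a curve of degree four, counted with multiplicity.

Let $Z$ be the union of its nonlinear components. The linear components contain at most eight points of $P$. A planar component of $Z$ is a conic, so at most two planes contain a component of $Z$. Hence some diagonal quadruple lies on $Z$ while its plane contains no component of $Z$. Therefore $\deg Z=4$, and $Z$ is an irreducible quartic or a union of two smooth conics $\Gamma_1,\Gamma_2$.

Consider the second case. If a grid plane contained $\Gamma_1$, then $\Gamma_1$ would carry at most four points of $P$. At least $17$ diagonal quadruples would then lie on $\Gamma_2$, which is absurd. So no grid plane contains a conic, and every grid plane has exactly two of its points on each conic and none on both. Put $\chi_r(i)=1$ if $p^r_i\in\Gamma_1$, and $\chi_r(i)=0$ otherwise. Then $\sum_r\chi_r(i_r)=2$ for each grid plane. Comparing $v(i+1,0,0,-i-1)$ with $v(i,1,0,-i-1)$ shows that $\chi_1(i+1)-\chi_1(i)$ does not depend on $i$. So $\chi_1$ is constant, and likewise $\chi_2,\chi_3,\chi_4$. Thus each conic contains two sequences. Its plane meets $Z$ in that conic only, and so avoids the other two.

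In both cases each component contains more than $16$ real points. Hence it equals its complex conjugate and has a smooth real point.
\end{proof}

\section{Growth of curves along an arrangement of lines}
\label{sec:growth}

The curves of Section \ref{sec:grids} contain only a bounded number of known points each. In this section we show that one of them contains a positive proportion of $P$. The only property of curves that we use is that two of them share few points.

We need the \emph{cutting lemma} \cite{CF}, \cite[Chapter 4]{Ma}: given $N$ lines in $\R^2$ and $1\le k\le N$, the plane can be divided into $O(N^2/k^2)$ triangles, possibly unbounded, such that the interior of each is met by at most $k$ of the lines.

\begin{proposition}[Growth]
\label{prop:growth}
For every $\beta>0$ there is $L_0$ such that the following holds for all $L\ge L_0$. Consider an arrangement of $N$ lines in $\RP^2$, and a family of sets of these lines, any two of which share at most $16$ lines. Let $W$ be a set of at least $\beta N^2$ vertices. Suppose that to each $w\in W$ we have assigned a member $\Gamma_w$ of the family and a line $\ell_w\in\Gamma_w$ through $w$, with this property: there are $2L+1$ vertices on $\ell_w$ within $L$ edges of $w$, and each of them lies on a second line of $\Gamma_w$.

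Then some $\Gamma_w$ contains at least $\beta N/4$ lines.
\end{proposition}

\begin{proof}
For real $k\ge1$, call $w\in W$ \emph{$k$-rich} if at least $k^{9/10}$ of the vertices on $\ell_w$ within $k$ edges of $w$ lie on a second line of $\Gamma_w$. By hypothesis, every $w$ is $k$-rich for $k\le L$. We claim that for $L\le k\le N$
\begin{equation}
\label{eq:loss}
\#\{w\in W:\ w\text{ is $k^{2/3}$-rich but not $k$-rich}\}=O\bigl(N^2k^{-1/10}\bigr).
\end{equation}

Choose a line at infinity that contains no vertex, and apply the cutting lemma. A vertex inside a side of a triangle lies on a line that enters the triangle. So each triangle has $O(k)$ vertices on its boundary. We discard all of these, $O(N^2/k)$ in total.

Let $T$ be the interior of a triangle and $\ell$ a line meeting $T$. The vertices on $\ell\cap T$ are consecutive, and there are at most $k$ of them. We discard the first and the last $\lceil k^{2/3}\rceil$ among them. There are $O(N^2/k)$ pairs $(\ell,T)$, so this removes $O(N^2k^{-1/3})$ vertices.

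Call a member of the family \emph{heavy} for $T$ if at least $k^{3/5}$ of its lines meet $T$. Let $w\in T$ be a $k^{2/3}$-rich vertex that has not been discarded. All vertices on $\ell_w$ within $k^{2/3}$ edges of $w$ lie in $T$. Since $\frac23\cdot\frac9{10}=\frac35$, the set $\Gamma_w$ is heavy for $T$. By Lemma \ref{lem:heavy} below, there are at most $2k$ pairs $(\ell,\Gamma)$ such that $\Gamma$ is heavy for $T$ and $\ell\in\Gamma$ meets $T$.

Fix such a pair, and consider the vertices $w\in W\cap T$ with $(\ell_w,\Gamma_w)=(\ell,\Gamma)$. They lie on $\ell$ within $k$ edges of one another, and each lies on a second line of $\Gamma$. If there are at least $k^{9/10}$ of them, they are therefore all $k$-rich. So $T$ contains at most $2k\cdot k^{9/10}$ undiscarded vertices that are $k^{2/3}$-rich but not $k$-rich. Summing over the $O(N^2/k^2)$ triangles proves \eqref{eq:loss}.

Now put $k_j=N^{(2/3)^j}$, and let $J$ be the first index with $k_J\le L$. Every $w\in W$ is $k_J$-rich. By \eqref{eq:loss}, the number of $w\in W$ that are not $N$-rich is
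\[
O\Bigl(N^2\sum_{j<J}k_j^{-1/10}\Bigr)=O\bigl(N^2L^{-1/10}\bigr),
\]
because $k_{J-1}>L$ and $k_{j-1}=k_j^{3/2}$. If $L_0$ is large, at least $\beta N^2/2$ vertices $w$ are thus $N$-rich, and for these $|\Gamma_w|\ge N^{3/5}$. By Lemma \ref{lem:heavy} with $k=N$, they use at most $2N$ pairs $(\ell_w,\Gamma_w)$. So one pair $(\ell,\Gamma)$ is assigned to at least $\beta N/4$ vertices. Each of these lies on a second line of $\Gamma$, and those lines are distinct.
\end{proof}

\begin{lemma}
\label{lem:heavy}
Let $k$ be sufficiently large. Let $S_1,\dots,S_h$ be subsets of a set with at most $k$ elements, with $|S_i|\ge k^{3/5}$ and $|S_i\cap S_j|\le16$ for $i\ne j$. Then $\sum_i|S_i|\le2k$.
\end{lemma}

\begin{proof}
By inclusion and exclusion, the sizes of any $g$ of the sets add up to at most $k+8g^2$. For $g\le\lceil2k^{2/5}\rceil$ and large $k$ this is less than $2k$. But the sizes of $\lceil2k^{2/5}\rceil$ sets would add up to at least $2k$. So $h<\lceil2k^{2/5}\rceil$, and we may take $g=h$.
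\end{proof}

\section{Sets with few ordinary planes}
\label{sec:proof}

We now prove the structure theorem. For a given $L\ge10$ we fix a grid at each $L$-center $w$, and denote its base curve by $Z(w)$. The first lemma shows that a curve with many points of $P$ has to appear in most of the grids that it meets.

\begin{lemma}
\label{lem:dilution}
Let $\Gamma$ be an irreducible curve of degree at most four, and let $f,a\in P$ be distinct. There are at most $16n/L$ points $b\in P\cap\Gamma\setminus\{f,a\}$ such that the plane $fab$ is an $L$-center $w$ with $\Gamma\not\subset Z(w)$.
\end{lemma}

\begin{proof}
Among the $L$-centers $w$ on the line $f^*\cap a^*$ with $\Gamma\not\subset Z(w)$, choose a maximal collection whose members are more than $L$ edges apart. It has at most $n/L$ members. For every $b$ as in the lemma, $b^*$ crosses the line within $L$ edges of a chosen $w$. By Definition \ref{def:grid} (ii), $b$ then lies on $Z(w)$. Finally, $Z(w)\cap\Gamma$ has at most $16$ points.
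\end{proof}

For the last step we quote \cite[Proposition A.5]{GT}.

\begin{lemma}[Green--Tao]
\label{lem:coset}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $A,B,E$ be subsets of an abelian group whose sizes are within $k\le\varepsilon_0N$ of $N$. Suppose that $a+b\notin E$ for at most $kN$ pairs $(a,b)\in A\times B$. Then there are a finite subgroup $H$ and elements $x,y$ such that $A$, $B$, $E$ differ from $x+H$, $y+H$, $x+y+H$, respectively, in at most $7k$ elements.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $K\le cn$ for an absolute constant $c$ as small as we wish, since otherwise (i) holds with $C=1/c$. In particular $n\ge1/c$ is large.

\emph{Step 1: a plane with many points.}
Suppose that a plane $\Pi$ contains exactly $n-s$ points of $P$, where $s\le n/3$. Let $f\in P\setminus\Pi$. For $a,b\in P\cap\Pi$, the plane $fab$ is ordinary unless it contains another point $f'\in P\setminus\Pi$. In that case the line $ab$ passes through the point $ff'\cap\Pi$, which is not in $P$. So each $f'$ excludes at most $(n-s)/2$ pairs $\{a,b\}$. The number of ordinary planes is therefore at least
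\[
s\left(\binom{n-s}2-(s-1)\frac{n-s}2\right)=\frac{s(n-s)(n-2s)}2\ge\frac{sn^2}9 .
\]
Thus $s\le9K$ and (i) holds. From now on, every plane contains fewer than $2n/3$ points of $P$.

\emph{Step 2: curves with many points.}
By Beck's theorem \cite{Be}, $N$ points of the plane with at most $N-s$ collinear span at least a constant multiple of $Ns$ lines. Applied to the projection of $P$ from $f$, it shows that each plane $f^*$ contains at least $2\beta n^2$ vertices, with an absolute $\beta>0$. Take $L=\max(L_0,10)$, with $L_0$ from Proposition \ref{prop:growth}. By Proposition \ref{prop:centers}, for all but $O(K)$ points $f\in P$ the plane $f^*$ contains at least $\beta n^2$ vertices that are $L$-centers. Call these points $f$ \emph{typical}.

Let $f$ be typical and let $w\in f^*$ be an $L$-center, say with $f=p^1_0$. By Proposition \ref{prop:curve}, some component of $Z(w)$ contains two of the other three sequences, say the second and the third. This component is either an irreducible base curve or a conic whose plane avoids $f$. Let $\Gamma_w$ be the set of lines $f^*\cap a^*$, for the points $a\in P\setminus\{f\}$ on this component, and put $\ell_w=f^*\cap(p^2_0)^*$. The vertices of $\ell_w$ within $L$ edges of $w$ are the $v(0,0,i,-i)$, and these lie on the planes $(p^3_i)^*$.

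So Proposition \ref{prop:growth} applies in the plane $f^*$. With $\delta=\beta/5$, it gives a curve containing at least $\delta n$ points of $P$, which is an irreducible base curve or a conic whose plane avoids $f$. Call it $\Gamma_1$. Since $K\le cn$, it contains a typical point $f'$, and we repeat the argument with $f'$. We obtain one of the following:
\begin{itemize}
\item an irreducible base curve with at least $\delta n$ points of $P$, which we now denote by $\Gamma_1=\Gamma_2$, or
\item two conics $\Gamma_1,\Gamma_2$ in different planes, each with at least $\delta n$ points of $P$.
\end{itemize}

\emph{Step 3: almost all points lie on $\Gamma_1\cup\Gamma_2$.}
We now take $L=\lceil128/\delta^2\rceil$. Fix $f\in P$ and consider the pairs $(a,b)\in(P\cap\Gamma_1)\times(P\cap\Gamma_2)$, of which there are at least $\delta^2n^2$. We discard
\begin{itemize}
\item at most $3n$ pairs for which $f,a,b$ are not distinct,
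\item at most $4n$ pairs for which the plane $fab$ contains $\Gamma_1$ or $\Gamma_2$,
\item at most $32n^2/L$ pairs for which $fab$ is an $L$-center $w$ and $Z(w)$ does not contain both $\Gamma_1$ and $\Gamma_2$ (Lemma \ref{lem:dilution}).
\end{itemize}
At least $\delta^2n^2/2$ pairs remain, and each plane accounts for at most $16$ of them. If $fab$ is an $L$-center $w$ for one of these pairs, then $Z(w)=\Gamma_1\cup\Gamma_2$, and so $f\in\Gamma_1\cup\Gamma_2$. Otherwise $f^*$ contains at least $\delta^2n^2/32$ vertices that are not $L$-centers. By Proposition \ref{prop:centers}, the second case occurs for only $O(K)$ points $f$. Hence $Z=\Gamma_1\cup\Gamma_2$ is a base curve, and it contains all but $O(K)$ points of $P$.

\emph{Step 4: the group.}
Let $A_i\subset G$ be the set of points of $P$ on $\Gamma_i$ that are smooth on $Z$. Then $|A_i|\ge\delta n-2$. Call $(a,a',b)\in A_1\times A_1\times A_2$ \emph{bad} if $\omega-a-a'-b\notin A_2$.

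There are $O(n^2)$ triples with a repeated point. For any other bad triple, the plane $aa'b$ contains no component of $Z$, and by \eqref{eq:abel} its fourth point on $Z$ is not in $P$. So this plane is ordinary or contains one of the $O(K)$ points $f\in P\setminus Z$. In the latter case $f,a,b$ determine the plane and leave at most four choices for $a'$. Hence there are $O(Kn^2)$ bad triples.

For some $(a',b)$, only $O(K)$ elements $a$ give a bad triple. Since $a\mapsto\omega-a-a'-b$ is injective, we get $|A_1|\le|A_2|+O(K)$. By symmetry, the two sizes differ by $O(K)$. Next, for some $a'$, only $O(Kn)$ pairs $(a,b)$ give a bad triple. Apply Lemma \ref{lem:coset} to $A_1$, $A_2$ and $\omega-a'-A_2$. It shows that $A_1$ and $A_2$ differ in $O(K)$ elements from cosets $x+H$ and $y+H$. If $Z$ is irreducible, these cosets coincide, and we may take $x=y$.

All but $O(Kn^2)$ triples in $A_1\times A_1\times A_2$ have $a,a'\in x+H$ and $b,\ \omega-a-a'-b\in y+H$. Since $K\le cn$, at least one triple does, and so $\omega\in2x+2y+H$. This is (ii).
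\end{proof}

\section{Checkerboard incircular nets}
\label{sec:nets}

We return to Laguerre geometry, in the quadric model of \cite{BLPT}. The oriented lines of the hyperbolic, elliptic or Euclidean plane are the points of the Laguerre quadric
\[
\lag:\quad x_1^2+x_2^2+\varepsilon x_3^2-x_4^2=0,\qquad \varepsilon=-1,\ 1,\ 0 .
\]
For $\varepsilon=0$ the vertex is omitted. For $\varepsilon=-1$ the tangents of the absolute conic are admitted as limiting lines. Oriented circles are the non-degenerate plane sections of $\lag$, and \emph{parallel} oriented lines are points on a common ruling. A \emph{hypercycle} is given by the intersection of $\lag$ with another quadric. Two sequences $(\ell_i)$, $(m_j)$ of points of $\lag$ form a \emph{checkerboard incircular net} if $\ell_i,\ell_{i+1},m_j,m_{j+1}$ are coplanar whenever $i+j$ is even. We allow a line to occur several times in the net.

\begin{theorem}
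\label{thm:laguerre}
Consider $n$ oriented lines in the hyperbolic, elliptic or Euclidean plane, no three of them parallel. Suppose that at most $Kn^2$ oriented circles touch exactly three of them, where $K\ge1$. Then
\begin{enumerate}
\item all but $O(K)$ of the lines touch one oriented circle, or
\item after adding and removing $O(K)$ lines, we obtain the set of lines of a periodic checkerboard incircular net, all of which touch one hypercycle.
\end{enumerate}
\end{theorem}

\begin{proof}
As before, we may assume that $K\le cn$ with $c$ small. The lines form a set $P\subset\lag$. No three of its points are collinear, since they would lie on a ruling. An ordinary plane with a degenerate section contains two points of $P$ on a ruling. There are at most $n$ such pairs, and so at most $n^2$ such planes. Thus Theorem \ref{thm:main} applies with $K+1$ in place of $K$.

A plane with five points of $P$ has a non-degenerate section, so case (i) of that theorem gives (i). In case (ii), each component of $Z$ has more than eight points on $\lag$ and therefore lies in $\lag$. Hence $\lag$ belongs to the pencil of quadrics through $Z$, and $Z$ defines a hypercycle.

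The finite group $H$ is large, so $G$ is $\R/\Z$ or $\R/\Z\times\Z/2$. The subgroup $H_0=H\cap\R/\Z$ is cyclic of index at most two, and it equals $H$ if $Z$ is reducible. Let $h$ generate $H_0$. Choose $x_1,x_2$ with $x+H=(x_1+H_0)\cup(x_2+H_0)$, choose $x_3\in y+H$, and put $x_4=\omega-x_1-x_2-x_3\in y+H$. Define
\[
\ell_{2k}=x_1+kh,\quad \ell_{2k+1}=x_2-kh\quad\text{on }\Gamma_1,\qquad
m_{2k}=x_3-kh,\quad m_{2k+1}=x_4+kh\quad\text{on }\Gamma_2 .
\]
These periodic sequences run exactly through the coset configuration. If $i+j$ is even, then $\ell_i+\ell_{i+1}+m_j+m_{j+1}=\omega$, so the four points are coplanar by \eqref{eq:abel}.
\end{proof}

\begin{remark}
For $\varepsilon=1$ the quadric $\lag$ is a sphere, and there are no parallels. By stereographic projection, Theorem \ref{thm:main} therefore describes all sets of $n$ points in the plane with at most $Kn^2$ three-point circles, where straight lines count as circles. Up to $O(K)$ points, such a set lies on one circle or is a coset configuration. This removes the relation between $n$ and $K$ from the structure theorem of \cite{LMN}.
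\end{remark}

\appendix
\section{The planar case}
\label{sec:planar}

Proposition \ref{prop:growth} also applies to sets in the plane, with cubics in place of base curves. The smooth real points of an irreducible real cubic form an abelian group, in which the sections by lines are the triples with a fixed sum $\omega$.

\begin{theorem}
\label{thm:planar}
There are absolute constants $c,C>0$ with the following property. Let $P\subset\RP^2$ be a set of $n\ge2$ points with at most $Kn$ ordinary lines, where $K\ge1$. Suppose that no line contains more than $c\sqrt{n/K}$ points of $P$. Then $P$ differs in at most $CK$ points from a coset $x+H$ of a finite subgroup of an irreducible cubic, with $\omega\in3x+H$.
\end{theorem}

\begin{proof}
Put $M=c\sqrt{n/K}$. Since $M\ge2$, we have $K\le c^2n/4$, and $n$ is large if $c$ is small. Consider the dual arrangement of lines. Define \emph{triangular grids} and $L$-centers as in Definition \ref{def:grid}, with three sequences, collinear triples, and one index fixed in (ii).

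\emph{Most vertices are centers.}
Suppose that all vertices fewer than $d$ edges from $w$ are regular. Building up ring by ring, we map the hexagon of radius $d$ in the triangular lattice onto the triangles at these vertices, with lattice lines going to lines of the arrangement. Let $d=2L+1$ and $n>4L+1$. As in Proposition \ref{prop:centers}, the lattice lines with indices $|i|\le L$ have distinct images, so $w$ is an $L$-center.

Hence a regular vertex $w$ that is not an $L$-center is within $2L$ edges of an irregular vertex. Apply the development with $d$ equal to the distance to a nearest one. It shows that $w$ is reached from an irregular vertex by a path through regular vertices, of length at most $2L$, which is straight except for at most one turn. There are $O(L^2)$ such paths for each initial edge. By Lemma \ref{lem:melchior},
\begin{equation}
\label{eq:planarcenters}
\sum_{v\text{ not an $L$-center}}m(v)=O(L^2Kn).
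\end{equation}

\emph{A grid of size $L\ge2$ lies on a cubic} (cf.\ \cite[Section 4]{GT}).
For indices with $i_1+i_2+i_3=0$, consider the nine points $p^r_{i_r-1},p^r_{i_r},p^r_{i_r+1}$. Adding the even, or the odd, permutations of $(-1,0,1)$ to the indices gives two triples of lines that meet in exactly these points. By Chasles' theorem, a cubic through eight of them contains the ninth.

Take a real cubic through $p^1_2$ and the nine points belonging to $(0,0,0)$. The index triples $(1,-1,0)$, $(1,0,-1)$, $(0,-1,1)$, $(0,1,-1)$, $(-1,1,0)$ show that it contains all points with $|i|\le2$. The permutations of $\pm(t,1-t,-1)$ then lead from $|i|\le t$ to $|i|\le t+1$.

For $L>M$ this cubic is irreducible. Indeed, three lines cannot carry its $6L+3$ grid points. If it were a line and a smooth conic, the line would contain a point from each of the disjoint collinear triples with indices $(i,i,-2i)$, and there are at least $L$ of these.

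\emph{One cubic.}
By Beck's theorem there are at least $2\beta n^2$ vertices, with an absolute $\beta>0$. Take $L=\lceil M\rceil+L_0=O(M)$. By \eqref{eq:planarcenters}, only $O(c^2n^2)$ vertices are not $L$-centers. So for small $c$, Proposition \ref{prop:growth} gives an irreducible cubic $\Gamma$ with at least $\beta n/4$ points of $P$.

Now take $L=\lceil72/\beta\rceil$ and $f\in P\setminus\Gamma$. The cubic of a grid centered on $f^*$ contains $f$, so it meets $\Gamma$ in at most nine points. As in Lemma \ref{lem:dilution}, at most $9n/L\le\beta n/8$ points of $P\cap\Gamma$ have duals that cross $f^*$ at an $L$-center. A line meets $\Gamma$ in at most three points, so $f^*$ contains at least $\beta n/24$ vertices that are not $L$-centers. By \eqref{eq:planarcenters}, there are $O(K)$ such points $f$.

\emph{The group.}
Let $A$ be the set of smooth points of $\Gamma$ that lie in $P$. If $a,b\in A$ are distinct and $\omega-a-b\notin A$, then the line $ab$ is ordinary or contains a point of $P\setminus\Gamma$. So there are $O(Kn)$ such pairs. Apply Lemma \ref{lem:coset} to $A$, $A$ and $\omega-A$. It shows that $A$ differs from some $x+H$, and $\omega-A$ from $2x+H$, in $O(K)$ elements. Hence $\omega\in3x+H$.
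\end{proof}

\begin{corollary}[Stability in the orchard problem]
Let $K\ge1$, and let $P\subset\RP^2$ be a set of $n$ points, no four collinear, with at least $n^2/6-Kn$ three-point lines. Then $P$ differs in $O(K)$ points from a coset of a finite subgroup of an irreducible cubic.
\end{corollary}

\begin{proof}
There are at most $\binom n2-3(n^2/6-Kn)\le3Kn$ ordinary lines. If $c\sqrt{n/(3K)}\ge3$, apply Theorem \ref{thm:planar}. Otherwise $n=O(K)$, and the statement is trivial.
\end{proof}

\begin{remark}
The bound on collinear points is used to exclude grids on reducible cubics. For a grid on three lines, no component contains two of the sequences, and Proposition \ref{prop:growth} does not apply. We do not know whether every planar set with $o(n^2)$ ordinary lines has all but $o(n)$ of its points on a cubic.
\end{remark}

\end{document}
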